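\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\G{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\E{\mathcal{E}}
\def\Hc{\mathcal{H}}
\def\I{\mathcal{I}}
\def\Ol{\mathcal{O}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\M{\mathbf{M}}
\def\K{\mathsf{K}}
\def\Fl{\mathscr{F}\ell}
\def\BC{\mathrm{BC}}
\def\Bun{\mathrm{Bun}}
\def\Gr{\mathrm{Gr}}
\def\gr{\mathrm{gr}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
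\def\Sh{\mathrm{Sh}}
\def\Spa{\mathrm{Spa}}
\def\Spd{\mathrm{Spd}}
\def\slp{\mathrm{sl}}
\def\err{\mathrm{err}}
\def\lan{\langle}
\def\ran{\rangle}
\def\ra{\rightarrow}
\def\ov{\overline}

\begin{document}

\title{Flips of $p$-adic period domains and uniformization of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The period maps of a basic local Shimura variety take values in two semistable loci, one on the de Rham side and one on the Hodge-Tate side. These loci correspond under the duality of towers only in the fully Hodge-Newton decomposable case. We prove that in general, and for arbitrary cocharacters, they are the two ends of a finite chain of flips between compact moduli spaces of modifications on the Fargues-Fontaine curve. The main step is a semistable reduction theorem. As an application, Cherednik-Drinfeld uniformization extends up to flips to all signatures: an adjoint Shimura variety of abelian type whose group is anisotropic at $p$ is joined to quotients of the weakly admissible period domain by a chain of smooth proper rigid analytic orbifolds.
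\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between the two period domains of a basic local Shimura variety. Chen-Fargues-Shen \cite{CFS} and Shen \cite{Sh} determined when this relation is as simple as possible. We describe it in all the remaining cases, and we deduce a form of $p$-adic uniformization for Shimura varieties which are not of Drinfeld type.
\\

Let $G$ be a reductive group over $\Q_p$, $\{\mu\}$ a conjugacy class of cocharacters, and $[b]\in B(G,\mu)$ the basic element. Period domains depend only on the adjoint group, so we take $G$ \emph{adjoint}. We work over $C=\mathbb{C}_p$. On the Hodge-Tate side, the $B_{dR}^+$-affine Schubert variety $\Gr_{\leq\mu^{-1}}$ contains the open Harder-Narasimhan stratum $\Gr^{ss}_{\leq\mu^{-1}}$, which contains the basic Newton stratum $\Gr^{[b]}_{\leq\mu^{-1}}$. On the de Rham side, $\Gr_{\leq\mu}$ contains the weakly admissible locus $\Gr_{\leq\mu}^{wa}$, which contains the admissible locus $\Gr_{\leq\mu}^{a}$. For minuscule $\mu$ the two Schubert varieties are the flag varieties $\Fl(G,\mu^{-1})$ and $\Fl(G,\mu)$. The duality of towers (\cite{Fal}, \cite{SW} section 23) identifies the quotients of the two smaller loci:
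\begin{equation}\label{E:intro}
[\Gr^{ss}_{\leq\mu^{-1}}/G(\Q_p)]\ \supset\ [\Gr^{[b]}_{\leq\mu^{-1}}/G(\Q_p)]=[\Gr^{a}_{\leq\mu}/J_b(\Q_p)]\ \subset\ [\Gr^{wa}_{\leq\mu}/J_b(\Q_p)].
\end{equation}
Call the middle stack $\X^\circ$. By \cite{CFS} and \cite{Sh}, either inclusion is an equality exactly when $(G,\mu)$ is fully Hodge-Newton decomposable, and such pairs form a short list \cite{GHN}. Outside this list, we ask how the two outer terms are related.

All the stacks in \eqref{E:intro} are open in the Hecke stack $\Hc$ of modifications $\E_0\dashrightarrow\E_1$ of $G$-bundles on the Fargues-Fontaine curve. The bundles $\E_0$ and $\E_1$ have the same parabolic reductions, so a reduction has two degrees. For a rational number $0<t<1$, the degree
\[\deg_t=(1-t)\deg_0+t\deg_1\]
defines open substacks $\X_t^{st}\subset\X_t\subset\Hc$ of stable and semistable modifications. They contain points where $\E_0$ or $\E_1$ is unstable. We call $(G,\mu)$ \emph{coprime} if no reduction to a maximal parabolic subgroup can have both degrees zero. This holds, for instance, if $G$ or $J_b$ is anisotropic.

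\begin{theorem}[Theorems \ref{T:chambers}, \ref{T:Langton}, \ref{T:sep}, \ref{T:flip}, Corollary \ref{C:HN}]\label{T1}
Let $\mu$ be arbitrary. There is an explicit finite set of walls in $(0,1)$ such that $\X_t$ is constant on each chamber between them, and the following holds.
\begin{enumerate}
\item In the first chamber $\X_t=[\Gr^{ss}_{\leq\mu^{-1}}/G(\Q_p)]$, and in the last one $\X_t=[\Gr^{wa}_{\leq\mu}/J_b(\Q_p)]$. Every $\X_t$ contains $\X^\circ$ as a dense open substack.
\item Every $\X_t$ is quasi-compact, its space $\M_t$ of S-equivalence classes is compact Hausdorff, and $\X_t^{st}$ has proper diagonal. If $(G,\mu)$ is coprime and $t$ is not a wall, then $\X_t$ is proper.
\item If $t$ is a wall and $t_\pm$ lie in the adjacent chambers, there are continuous surjections
\[\M_{t_-}\longrightarrow\M_t\longleftarrow\M_{t_+},\]
which are homeomorphisms outside a nowhere dense closed subset of $\M_t$ coming from Levi subgroups. Neither of $\X_{t_-}$, $\X_{t_+}$ contains the other.
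\item There is no wall if and only if $(G,\mu)$ is fully Hodge-Newton decomposable.
\end{enumerate}
\end{theorem}

We call the diagram in (3) a \emph{flip}. The spaces $\M_t$ are constructed only as topological spaces.
\\

Now let $\Sh$ be a compact Shimura variety of abelian type for an adjoint group, with local datum $(G,\mu)$ at $p$. For data of Drinfeld type, $\Sh$ at maximal level at $p$ is a finite union of quotients $\Gamma\backslash\Fl(G,\mu)^{wa}$ by cocompact lattices $\Gamma\subset J_b(\Q_p)$, see \cite{Dr,RZ,Va}. For other signatures, or other invariants of the division algebra, uniformization describes only the basic locus \cite{RZ,ShW}. The compact quotients $\Gamma\backslash\Fl(G,\mu)^{wa}$ still exist, and the next theorem relates them to the whole Shimura variety. Let $\Y_t$ be the pullback of $\X_t$ to the Igusa stack of \cite{Zh,Kim,DHKZ}. By a \emph{rigid orbifold} we mean the quotient of a smooth rigid space $W$ by an \'etale groupoid which is finite over $W\times W$.

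\begin{theorem}[Theorem \ref{T:global}]\label{T2}
Every $\Y_t$ is quasi-compact, and its stable locus is a rigid orbifold of dimension $\dim\Sh$. In the first chamber, $\Y_t$ is the quotient by $G(\Q_p)$ of the Harder-Narasimhan semistable locus of the Shimura variety of infinite level. In the last chamber, it is a finite disjoint union of quotients $[\Fl(G,\mu)^{wa}/\Gamma_j]$ by cocompact lattices.

In particular, if $G$ is anisotropic and $\Sh$ has level $G(\Q_p)$, there is a chain
\[\Sh=\Y_{(0)}\dashrightarrow\Y_{(1)}\dashrightarrow\cdots\dashrightarrow\Y_{(r)}=\coprod_j[\Fl(G,\mu)^{wa}/\Gamma_j]\]
of proper rigid orbifolds, whose steps are the pullbacks of the flips of Theorem \ref{T1}.
\end{theorem}

The Drinfeld case has $r=0$. In the first example with $r=1$, a compact quotient of the complex $2$-ball is one step away from a finite union of quotients of $\PP^2$ by finite groups (Example \ref{Ex}). Thus the global steps are isomorphisms between open subspaces, but are not bimeromorphic in general.
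\\

The main difficulty is quasi-compactness. In the two extreme chambers there is a $p$-adic group acting on a proper space, and for minuscule $\mu$ one can minimize a norm along its orbits. The other chambers come with no such presentation. Nor does the valuative criterion help, since $\X_t$ satisfies it for trivial reasons. We start from a quasi-compact open substack of $\Hc$ and remove its unstable strata one at a time. The distance to a stratum is measured by the failure of some equations in Banach-Colmez spaces to have a solution. We show that any point of a chart which is close to the stratum is isomorphic to a point of the same chart at least twice as far from it. This plays the role of the elementary modification in Langton's algorithm \cite{La}.

For Theorem \ref{T2}, we observe that the Igusa stack is the quotient of $\Sh$ by a smooth groupoid of \emph{rigid spaces}. Hence $\Y_t$ is such a quotient of a flag bundle over $\Sh$. Unlike in algebraic geometry, finiteness of stabilizers does not give an \'etale atlas: the quotient of a disc by a smaller disc acting by translation has none. It is the properness of the diagonal in Theorem \ref{T1} which allows us to find slices.
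\\

For minuscule $\mu$ our stability condition is the analogue of parabolic stability \cite{MS}, and the idea of varying it comes from Boden-Hu \cite{BH} and Thaddeus \cite{Th}. The Harder-Narasimhan theory of the extreme chambers is developed in \cite{DOR,F2,CI,Sh,NV}. For minuscule $\mu$, their cocompactness is a theorem of Shram \cite{Shr}, who also proves the corresponding case of our Lemma \ref{L:limits}. Earlier results on fundamental domains are in \cite{PV,F2}. Mieda \cite{Mi} and Shram \cite{Shr} show, for minuscule $\mu$, that $\X^\circ$ itself is quasi-compact only in the fully Hodge-Newton decomposable case. To our knowledge the intermediate stacks, the flips and the rigid structure on $\Y_t^{st}$ are new.
\\

The paper is organized as follows. Section 2 sets up $t$-stability, and section 3 determines the walls and the extreme chambers. Section 4 proves quasi-compactness and section 5 separatedness. In section 6 we construct the flips and return to the fully Hodge-Newton decomposable case. Section 7 treats Shimura varieties.

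\section{Stability of modifications on the Fargues-Fontaine curve}

All v-stacks are over $\Spd\,C$. For a perfectoid space $S$ over $C$, let $X_S$ be the Fargues-Fontaine curve of $S^\flat$, with its divisor $\infty$. At a geometric point $\Spa(F,F^+)$, bundles do not depend on $F^+$. We view them as bundles on the schematic curve, whose function field we denote by $K$. The field $\Q_p$ is algebraically closed in $K$. Throughout, $t\in(0,1)\cap\Q$.

\subsection{Vector bundles}
A \emph{modification} $W=(W_0,W_1)$ is a pair of vector bundles with an identification away from $\infty$ which is meromorphic along $\infty$. We write $\mathbf{1}=(\Ol,\Ol)$. Over a geometric point, a subspace $U\subset W_K$ defines saturated subbundles $U_i\subset W_i$. Put
\[\deg_iU=\deg U_i,\qquad \deg_tU=(1-t)\deg_0U+t\deg_1U,\qquad \slp_t=\deg_t/\dim.\]
A morphism which is generically an isomorphism does not decrease $\deg_t$, and it preserves $\deg_t$ only if it is an isomorphism. So the Harder-Narasimhan (HN) formalism of \cite{FF} 5.5 applies. In particular
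\begin{equation}\label{E:submod}
\deg_tU+\deg_tU'\leq\deg_t(U\cap U')+\deg_t(U+U'),
\end{equation}
and a morphism between $t$-semistable objects of slope $0$ induces an isomorphism from its coimage onto its saturated image, both of degree $0$.

\begin{lemma}\label{L:tensor}
If $W$ and $W'$ are $t$-semistable, so is $W\otimes W'$.
\end{lemma}
\begin{proof}
We use the argument of Ramanan-Ramanathan (\cite{RR} section 3), noting that all its choices are made over $K$. Let $U\subset W_K\otimes W'_K$ have dimension $r>0$. Consider the line $\det U$ in the representation $\wedge^r(W_K\otimes W'_K)$ of $\SL(W_K)\times\SL(W'_K)$. If this line is semistable in the sense of invariant theory, some homogeneous invariant with rational coefficients does not vanish on it. Otherwise Kempf's optimal cocharacter \cite{Ke} defines flags $(F_j)$ in $W_K$ and $(F'_k)$ in $W'_K$. By \cite{RR} Proposition 1.12, some homogeneous semi-invariant of the Levi subgroup, of weight dominant for these flags, does not vanish on the leading term of $\det U$. It can again be taken with rational coefficients.

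In either case, and for both $i=0,1$, this polynomial gives a non-zero map from a positive power of $\det U_i$ to a product of powers of the determinants of $W_i$, $W_i'$, $F_{j,i}$, $F'_{k,i}$. Taking degrees, we find
\[\slp_iU\leq\slp_iW+\slp_iW'+\sum_ja_j(\slp_iF_j-\slp_iW)+\sum_ka'_k(\slp_iF'_k-\slp_iW'),\]
with $a_j,a_k'\geq0$ independent of $i$. The same inequality then holds for $\slp_t$, and there both sums are $\leq0$.
\end{proof}

\subsection{$G$-structures}\label{S:G}
Let $\Hc$ be the stack of modifications $x=(\E_0\dashrightarrow\E_1)$ of $G$-bundles at $\infty$, bounded by $\mu^{-1}$, with $\E_0$ in the connected component of the trivial bundle. Let $h_i:\Hc\ra\Bun_G$ send $x$ to $\E_i$. Our signs are those of \cite{Sh}: the fibre of $h_0$ at the trivial bundle is $\Gr_{\leq\mu^{-1}}$, and the fibre of $h_1$ at $\E_b$ is $\Gr_{\leq\mu}$. These are proper spatial diamonds (\cite{SW} 19.2.4), so $\Hc$ is an Artin v-stack by \cite{FS} IV.1.19.

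Let $H$ be the quasi-split inner form of $G$. As $G$ is adjoint, there is an isomorphism $\Bun_G\simeq\Bun_H$ compatible with modifications (\cite{CFS} 5.1), and we regard $\E_0,\E_1$ as $H$-bundles. A representation $V$ of $H$ gives a modification $x(V)$.

Fix $A\subset T\subset B\subset H$, a maximal split torus, its centralizer and a Borel subgroup, and put $\mathfrak{a}=X_\ast(A)_\Q$. For $\nu\in\mathfrak{a}$, let $P(\nu)$ be the parabolic subgroup whose roots are non-negative on $\nu$. For a relative simple root $\alpha$, let $P_\alpha$ be the corresponding maximal standard parabolic subgroup and $M_\alpha$ its Levi subgroup. Let $\varpi_\alpha$ be the sum of the fundamental weights of the simple roots restricting to $\alpha$. Put
\[\mu^\ast=-w_0\mu,\qquad\Sigma=\{\lambda\in X_\ast(T)\,|\,\lambda_{dom}\leq\mu^\ast\}.\]

Let $x$ be a geometric point of $\Hc$. A \emph{reduction} $\sigma$ of $x$ to a parabolic subgroup $P=P(\nu)$, with Levi subgroup $M$, is a reduction of its generic fibre. It extends to both $\E_i$, and gives vectors $v_i(\sigma)\in\mathfrak{a}$, central in $M$, with $\lan\chi,v_i(\sigma)\ran=\deg\chi_\ast\E_{i,P}$ for all rational characters $\chi$ of $P$. Put $v_t=(1-t)v_0+tv_1$. For $P=P_\alpha$ put $d_t(\sigma)=\lan\varpi_\alpha,v_t(\sigma)\ran$. Then
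\begin{equation}\label{E:degrees}
d_0(\sigma)\in c_\alpha+\Z,\qquad d_1(\sigma)-d_0(\sigma)\in\lan\varpi_\alpha,\Sigma\ran.
\end{equation}
Here $c_\alpha\in[0,1)$ represents the value of $\varpi_\alpha:\pi_1(H)_{\mathrm{Gal}}\ra\Q/\Z$ on the first Chern class of $\E_0$, and depends only on $G$. The second relation holds because the induced modification of $M$-bundles has type in $\Sigma$ (\cite{Sh} 6.3). For the same reason $v_1-v_0$ takes finitely many values.

We call $x$ \emph{$t$-semistable} (resp.\ \emph{$t$-stable}) if $d_t(\sigma)\leq0$ (resp.\ $<0$) for all $\alpha$ and all reductions $\sigma$ to $P_\alpha$ over all extensions of $F$. Reductions of $x$ and subspaces of the $x(V)_K$ have only countably many numerical types. We always enlarge $F$ so that each type which occurs over an extension occurs over $F$. The HN filtrations of the $x(V)$ then commute with further extension.

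\begin{proposition}\label{P:HN}
There are a dominant $\nu=\nu_t(x)\in\mathfrak{a}$ and a reduction $\sigma$ of $x$ to $P(\nu)$ such that, for every $V$, the filtration of $V$ by $\nu$-weights induces the HN filtration of $x(V)$ indexed by slopes. We have $v_t(\sigma)=\nu$. Moreover $x$ is $t$-semistable if and only if $\nu=0$, if and only if $x(V)$ is $t$-semistable for one faithful $V$.
\end{proposition}
\begin{proof}
By Lemma \ref{L:tensor} and the semisimplicity of $\mathrm{Rep}\,H$, the HN filtrations form an exact tensor filtration of the fibre functor $V\mapsto x(V)_K$. It is split by a rational cocharacter (\cite{Sa} IV.2.4). The conjugacy class of this cocharacter is defined over $K$, hence over $\Q_p$, so its dominant member lies in $\mathfrak{a}$. This gives $\nu$ and $\sigma$.

Let $\chi$ be a dominant rational character of $P(\nu)$, and $V_\chi$ the representation of highest weight $\chi$. Its top $\nu$-weight space is the highest weight line, so $\lan\chi,v_t(\sigma)\ran=\lan\chi,\nu\ran$. Hence $v_t(\sigma)=\nu$. If $\nu\neq0$, choose $\alpha$ with $\lan\alpha,\nu\ran>0$. The induced reduction to $P_\alpha$ has $d_t=\lan\varpi_\alpha,\nu\ran>0$. If $\nu=0$, all $x(V)$ are $t$-semistable of slope $0$. A reduction to $P_\alpha$ gives a line of degree $md_t$ in $x(V_{m\varpi_\alpha})$, for $m>0$ sufficiently divisible, so $d_t\leq0$.
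\end{proof}

We call $\sigma$ the \emph{HN reduction} of $x$, and $(v_0(\sigma),v_1(\sigma))$ the \emph{type} of $x$.

\subsection{Families}
For a vector bundle $\V$ on $X_S$, let $\BC(\V)\ra S$ be its Banach-Colmez space of sections. We use the following facts from \cite{FS} II.2.16, II.3.5 and \cite{S} 23.11.
\begin{enumerate}
\item[(B1)] $\BC(\V)$ is a locally spatial diamond, partially proper over $S$, and $\PP(\V)=(\BC(\V)\setminus0)/\Q_p^\times$ is proper over $S$. In particular the vanishing of a section is a closed condition.
\item[(B2)] If all slopes of $\V$ are positive, then $\BC(\V)\ra S$ is cohomologically smooth, hence universally open.
\end{enumerate}
A \emph{solution} of a modification $W$, at a geometric point, is a pair of non-zero sections $\ell_i\in H^0(W_i)$ with $\ell_0\wedge\ell_1=0$ in $\wedge^2W_K$. A line $U\subset W_K$ is spanned by a solution if and only if $\deg_0U\geq0$ and $\deg_1U\geq0$.

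\begin{lemma}\label{L:open}
The locus in $|S|$ where a modification $W$ on $X_S$ has a solution is closed. The $t$-semistable and $t$-stable loci are open substacks $\X_t\supset\X_t^{st}$ of $\Hc$.
\end{lemma}
\begin{proof}
The first locus is the image of a closed subset of $\PP(W_0)\times_S\PP(W_1)$. Apply this to $x(V_{m\varpi_\alpha})$ twisted by $(\Ol(-a_0\infty),\Ol(-a_1\infty))$, imposing in addition the Pl\"ucker equations on $\ell_0$. We see that having a reduction to $P_\alpha$ with $md_0\geq a_0$ and $md_1\geq a_1$ is a closed condition. By \eqref{E:degrees}, the complements of $\X_t$ and $\X_t^{st}$ are finite unions of such loci, since for each difference $d_1-d_0$ only the smallest offending $d_0$ matters.
\end{proof}

The $(R,R^+)$-points of $\X_t$ and $\X_t^{st}$ do not depend on $R^+$. We call a v-stack with this property \emph{proper} if it is moreover quasi-compact with proper diagonal.

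Let $\sigma$ be a reduction of $x$ to $P=P(\lambda)$, with $\lambda\in X_\ast(A)$. Write $\gr_\sigma x$ for its pushout along $P\ra M\ra H$, and $\gr\,x$ when $\sigma$ is the HN reduction.

\begin{lemma}\label{L:deg}
There is a family $(x_z)\in\Hc(\underline{\Z_p}\times\Spa(F,F^+))$ with $x_0=\gr_\sigma x$ and with isomorphisms $g_z:x_z\simeq x$ for $z\neq0$, which has the following property. If $w$ is the top $\lambda$-weight of a representation $V$, the maps $z^wg_z$ extend to a morphism of families $\gamma_z:x_z(V)\ra x(V)$. The map $\gamma_0$ is the projection on the summand of weight $w$, followed by its inclusion in $x(V)$.
\end{lemma}
\begin{proof}
Conjugation by $\lambda(z)$ on $P$ extends to $z\in\mathbb{A}^1$, and at $z=0$ it is the projection on $M$. The coordinate $z$ of $\Z_p$ is a function on the relative curve. Push out the two $P$-bundles along this endomorphism. The fibre at $0$ is in $\Hc$, because the bound $\mu^{-1}$ and the condition on the component of $\E_0$ are closed conditions. The map $g_z$ is induced by $\lambda(z)^{-1}$, and $z^w\lambda(z)^{-1}$ acts on the weight $j$ part of $V$ by $z^{w-j}$.
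\end{proof}

In particular $\gr_\sigma x$ lies in the closure of $x$.

\section{Chambers and period domains}

A \emph{wall} is a number $t\in(0,1)$ of the form
\[t=-a/\lan\varpi_\alpha,\lambda\ran,\qquad a\in c_\alpha+\Z,\quad\lambda\in\Sigma.\]
There are finitely many walls. The components of their complement in $(0,1)$ are the \emph{chambers}. We call $(G,\mu)$ \emph{coprime} if there is no $\alpha$ with $c_\alpha=0$ and $0\in\lan\varpi_\alpha,\Sigma\ran$. The stack $\X^\circ$ of \eqref{E:intro} is the locus in $\Hc$ where $\E_0$ and $\E_1$ are both semistable.

\begin{lemma}\label{L:dense}
\begin{enumerate}
\item $\X^\circ$ is dense in $\Hc$.
\item Let $a\in c_\alpha+\Z$ and $\lambda\in\Sigma$. There is a point of $\Hc$ induced from a modification between semistable $M_\alpha$-bundles with $d_0=a$ and $d_1=a+\lan\varpi_\alpha,\lambda\ran$. It lies in $\X_t$ if and only if $d_t=0$.
\end{enumerate}
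\end{lemma}
\begin{proof}
(1) The modifications of type exactly $\mu^{-1}$ are dense (\cite{Sh} Proposition 6.2). On this locus $h_0$ and $h_1$ are cohomologically smooth (\cite{FS} VI.2.4), hence open. Finally the semistable locus is open and dense in $\Bun_G$ (\cite{FS} IV.1.23 and its proof).

(2) The map $\pi_1(M_\alpha)_{\mathrm{Gal}}\ra\pi_1(H)_{\mathrm{Gal}}$ is onto, and its kernel contains a coroot on which $\varpi_\alpha$ equals $1$. So by the classification of bundles \cite{F1}, there is a semistable $M_\alpha$-bundle in the required component with $d_0=a$. The argument of (1) for $M_\alpha$ gives a semistable modification of it of type $\lambda$. Let $x$ be the induced point. Decompose $V$ under the split centre of $M_\alpha$, which has rank one. Both bundles of each summand of $x(V)$ are semistable, so the summand is $t$-semistable. Its slope is the value of the corresponding weight on $v_t$. Now apply Proposition \ref{P:HN}.
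\end{proof}

\begin{theorem}\label{T:chambers}
\begin{enumerate}
\item $\X_t$ and $\X_t^{st}$ are constant on chambers, and $\bigcap_t\X_t=\X^\circ$.
\item In the first chamber $\X_t=[\Gr^{ss}_{\leq\mu^{-1}}/G(\Q_p)]$. In the last one $\X_t=[\Gr^{wa}_{\leq\mu}/J_b(\Q_p)]$.
\item If $(G,\mu)$ is coprime and $t$ is not a wall, then $\X_t=\X_t^{st}$. If $G$ or $J_b$ is anisotropic, then $(G,\mu)$ is coprime.
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{E:degrees}, the affine function $t\mapsto d_t(\sigma)$ either is zero, which is impossible in the coprime case, or vanishes in $(0,1)$ only at a wall. So its sign is constant on chambers. In the first chamber it is the sign of $d_0(\sigma)$ if $d_0(\sigma)\neq0$, and the sign of $d_1(\sigma)$ otherwise. Thus in that chamber $x\in\X_t$ if and only if $\E_0$ is semistable and $d_1(\sigma)\leq0$ whenever $d_0(\sigma)=0$.

The locus where $\E_0$ is semistable is $[\Gr_{\leq\mu^{-1}}/G(\Q_p)]$, by \cite{FS} III.4.5. There $\mathrm{ad}\,\E_0=\mathrm{Lie}\,G\otimes\Ol$, and the degree of the parabolic subalgebra defined by $\sigma$ is a positive multiple of $d_0(\sigma)$. Subbundles of degree $0$ of a trivial bundle are constant. So the reductions with $d_0=0$ are those given by maximal parabolic $\Q_p$-subgroups of $G$, and we obtain the condition defining $\Gr^{ss}_{\leq\mu^{-1}}$ (\cite{Sh} Corollary 2.7). The last chamber is symmetric, with $J_b$ in place of $G$ (\cite{Sh} 6.5). This proves (2).

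A point lying in both extreme chambers is therefore in $\X^\circ$, and clearly $\X^\circ\subset\X_t$ for all $t$. Finally, if $(G,\mu)$ is not coprime, Lemma \ref{L:dense} (2) gives a point of $\X^\circ$ with a reduction such that $d_0=d_1=0$. Then $G$ and $J_b$ both have a proper parabolic subgroup.
\end{proof}

\section{Semistable reduction}

\begin{theorem}\label{T:Langton}
For every $t$, the space $|\X_t|$ is quasi-compact.
\end{theorem}

Call an open substack $\U\subset\Hc$ \emph{good} if it contains $\X_t$, is stable under $x\mapsto\gr\,x$, has points of only finitely many types, and $|\U|$ is quasi-compact. We construct a good substack and then shrink it to $\X_t$.

\subsection{A first truncation}
We truncate by a very concave polygon, as is done in \cite{DG} for algebraic curves.

\begin{lemma}\label{L:good}
Good substacks exist.
\end{lemma}
\begin{proof}
Let $V$ be faithful of dimension $n$. Since the modifications are bounded, there is $c>0$ with $|\deg_0U-\deg_1U|\leq c$ for all $x$ and all $U\subset x(V)_K$. Put $\Theta(k)=3ck(n-k)$. Let $\U$ be the locus where $\deg_0U\leq\Theta(\dim U)$ for all $U$. It contains $\X_t$, and it is the preimage under $h_0$ of a finite open subset of $|\Bun_G|$. So $|\U|$ is the image of finitely many copies of $|\Gr_{\leq\mu^{-1}}|$, and is quasi-compact.

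For $x\in\U$, the HN polygon $\Pi$ of $x(V)$ for $\deg_t$ satisfies $\Pi\leq\Theta+c$. Hence $\nu_t$ is bounded on $\U$. As $v_0$ lies in a lattice and $v_1-v_0$ in a finite set, only finitely many types occur.

Let $W'=(\gr\,x)(V)$, which also has polygon $\Pi$. Suppose that $U\subset W'_K$ has dimension $k$ and $\deg_0U>\Theta(k)$. Then $0<k<n$ and $\Pi(k)\geq\deg_tU>\Theta(k)-c$, so
\[2\Pi(k)-\Pi(k-1)-\Pi(k+1)>6c-4c>0.\]
Thus the HN filtration of $W'$ has a step $U'$ of dimension $k$. Put $j=\dim(U+U')-k$. By \eqref{E:submod},
\[2\Theta(k)-2c<\deg_tU+\deg_tU'\leq\Pi(k-j)+\Pi(k+j)\leq2\Theta(k)-6cj^2+2c.\]
So $j=0$ and $U=U'$. But $U'$ has the same $\deg_0$ as the corresponding step of $x(V)$, which is at most $\Theta(k)$. This contradiction shows that $\gr\,x\in\U$.
\end{proof}

If $\U\subset\Hc$ is open and $|\U|$ is quasi-compact, there is a universally open surjection $S\ra\U$ with $S$ affinoid perfectoid. Indeed, take a quasi-compact part of a smooth atlas and apply \cite{S} 11.24. We call such a map a \emph{chart}.

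\subsection{Norms}\label{S:norms}
Let $S$ be affinoid perfectoid and $\V$ a vector bundle on $X_S$. Pull $\V$ back to the affinoid annulus $Y_{S,[1,p]}$, which surjects onto $X_S$, and write it as a direct summand of a free module. For a section $u$ of $\V$ over a geometric point of $S$, let $\|u\|$ be the largest spectral norm of its coordinates, normalized by $\|p\|=p^{-1}$. This is an ultrametric $\Q_p$-norm, unchanged by field extension. On the dense set of functions $\sum[a_n]p^n$ the spectral norm is the maximum of two Gauss norms. Hence $\|\cdot\|$ is a continuous function on $|\BC(\V)|$. Linear and bilinear maps of bundles on $X_S$ are bounded, uniformly on $S$.

By (B1), some quasi-compact open subset of $\BC(\V)\setminus0$ surjects onto $\PP(\V)$, and the norm is bounded above and below on it. So the \emph{shell} $\{p^{-1}\leq\|u\|\leq1\}$ is a closed subset of a quasi-compact open subset of $|\BC(\V)|$. We use this in the following form.
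\begin{enumerate}
\item[(T)] Let $T\ra S$ be a spatial diamond, $\tau\in|T|$, and $\mathbf{S}$ a fibre product of shells over $T$. The part $\mathbf{S}_\tau$ lying over the generalizations of $\tau$ is quasi-compact. An open set $O$ containing $\mathbf{S}_\tau$ contains all of $\mathbf{S}$ over some neighbourhood of $\tau$.
\end{enumerate}
Indeed $\mathbf{S}_\tau$ is pro-constructible in a spectral space. The image of $\mathbf{S}\setminus O$ in $|T|$ is pro-constructible too, so its closure is its set of specializations, which does not contain $\tau$.

\subsection{The distance to a stratum}
Let $W$ be a modification on $X_S$, with $S$ affinoid perfectoid. Choose $N>0$ such that both $W_i(N)$ have positive slopes, and sections $\theta,\theta'$ of $\Ol(N)$ on $X_C$ without common zero. We have exact sequences
\[0\ra W_i\xrightarrow{(\theta,\theta')}W_i(N)^2\xrightarrow{\ \partial\ }W_i(2N)\ra0,\qquad\partial(s,s')=\theta's-\theta s'.\]
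For sections $u_i=(s_i,s_i')$ of $W_i(N)^2$, put $u_0\wedge u_1=s_0\wedge s_1$. This is a section of $(\wedge^2W_0)(2N)(k\infty)$, for a fixed $k$ with $W_1\subset W_0(k\infty)$. Fix norms on all these bundles. For $u=(u_0,u_1)$ with $u_0,u_1\neq0$, put
\[\err(u)=\max\Big(\frac{\|\partial u_0\|}{\|u_0\|},\frac{\|\partial u_1\|}{\|u_1\|},\frac{\|u_0\wedge u_1\|}{\|u_0\|\|u_1\|}\Big).\]
For $y\in|S|$, let $\delta(y)$ be the infimum of $\err(u)$ over all such $u$ at all geometric points above $y$. The function $\delta$ is bounded. The infimum is attained, by quasi-compactness of shells, so $\delta(y)=0$ if and only if $W_y$ has a solution.

Let $\T\ra S\times S$ classify triples $(y,y',\gamma)$ with $\gamma:W_{y'}\ra W_y$ a morphism. It is closed in a Banach-Colmez space, hence a locally spatial diamond.

\begin{lemma}\label{L:key}
Let $\tau=(y,y',\gamma)$ be a geometric point of $\T$ with the following properties.
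\begin{enumerate}
\item[(a)] $\gamma$ factors as $W_{y'}\xrightarrow{\pi}\mathbf{1}\xrightarrow{\iota}W_y$.
\item[(b)] $W_{y'}$ has a solution, and $\gamma$ kills no solution over any extension.
\end{enumerate}
Then the inequality $\delta(y)\leq\frac12\delta(y')$ holds on a neighbourhood of $\tau$ in $|\T|$.
\end{lemma}
\begin{proof}
Primes denote sections at $y'$. We make four observations.

(i) \emph{There is $0<\eta\leq1$ such that near $\tau$, if $\err(u')\leq\eta$, then $\|\gamma u_i'\|\geq\eta\|u_i'\|$ for $i=0,1$.} Indeed the function $\max(\err(u'),\min_i\|\gamma u'_i\|/\|u'_i\|)$ is continuous and invariant under scaling. By (b) it is positive over the generalizations of $\tau$. Apply (T).

Put $\epsilon=\eta^2/2$.

(ii) \emph{Near $\tau$ we have $\|\gamma u_0'\wedge\gamma u_1'\|\leq\epsilon\|u_0'\wedge u_1'\|$.} This holds because $\wedge^2\gamma$ vanishes at $\tau$, by (a).

(iii) \emph{There is a constant $A_1$ such that near $\tau$, for each section $e$ of $W_{i,y'}(2N)$, there is after a field extension a section $\xi$ of $W_{i,y}(N)^2$ with}
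\[\|\xi\|\leq A_1\|e\|,\qquad\|\partial\xi-\gamma e\|\leq\epsilon\|e\|,\qquad\|\xi\wedge\gamma u'_{1-i}\|\leq\epsilon\|e\|\|u'_{1-i}\|\quad\textit{for all }u'_{1-i}.\]
Consider first a point over a generalization of $\tau$. Since $H^1(X_F,\Ol)=0$, we can write $\pi e=\partial\zeta$ with $\zeta$ a section of $\Ol(N)^2$. Then $\xi=\iota\zeta$ satisfies $\partial\xi=\gamma e$, and the bundle map $\xi\wedge\gamma(\cdot)$ is zero. Now fix a small $\epsilon'>0$. The conditions
\[\|\xi\|<A',\qquad\|\partial\xi-\gamma e\|<\epsilon',\qquad\|\xi\wedge\gamma(\cdot)\|<\epsilon'\]
define an open set of pairs $(e,\xi)$ over $\T$. Its projection to the space of $e$ is open by (B2). As $A'$ grows, these projections cover the part $\mathbf{S}_\tau$ of the shell. By (T), one of them contains the shell over a neighbourhood of $\tau$. Scaling by powers of $p$ gives (iii).

(iv) \emph{For any $r_0>0$ we have $\delta(y')<r_0$ near $\tau$.} Indeed the set $\{\err(u')<r_0\}$ is open, it has a point above $\tau$ by (b), and its image is open by (B2).

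Let $A_2$ be a bound for the wedge product. Choose $r_0\leq\eta$ with $A_1r_0<\eta$ and $A_2A_1^2r_0\leq\epsilon$. At a point where (i)-(iv) hold, take $u'$ with $r=\err(u')<r_0$. Let $\xi_i$ be given by (iii) for $e=\partial u_i'$, and put $u_i=\gamma u_i'-\xi_i$. Then $\|\xi_i\|\leq A_1r\|u_i'\|<\eta\|u_i'\|$, so $\|u_i\|\geq\eta\|u_i'\|$ by (i). By (iii), $\|\partial u_i\|\leq\epsilon r\|u_i'\|$. Expand $u_0\wedge u_1$ into four terms. By (ii), (iii) and the choice of $r_0$, each has norm at most $\epsilon r\|u_0'\|\|u_1'\|$. Hence $\err(u)\leq\epsilon r/\eta^2=r/2$. Take the infimum over $u'$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Langton}}
Let $\U\neq\X_t$ be good. It suffices to find a good substack of $\U$ with fewer types.

Fix a rational inner product on $X_\ast(T)_\Q$ invariant under the Weyl and Galois groups. Choose a point of $\U$ for which $\nu=\nu_t$ has maximal length, and let $(v_0,v_1)$ be its type. Choose $m>0$ such that $\chi=m(\nu,\cdot)$ is a character, and put $a_i=\lan\chi,v_i\ran$. Consider on $\U$ the family
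\[W_x=x(V_\chi)\otimes(\Ol(-a_0\infty),\Ol(-a_1\infty)).\]
Suppose that $x\in\U$ and that a line $U\subset x(V_\chi)_K$ is spanned by a solution of $W_x$. Then $\deg_iU\geq a_i$, and by Proposition \ref{P:HN},
\[m(\nu,\nu)=(1-t)a_0+ta_1\leq\deg_tU\leq\lan\chi,\nu_t(x)\ran=m(\nu,\nu_t(x))\leq m(\nu,\nu).\]
So $\nu_t(x)=\nu$, the line $U$ is the highest weight line for the HN reduction, and $\deg_iU=a_i$. In particular $U$ defines a subobject of $W_x$ isomorphic to $\mathbf{1}$.

It follows that the locus $Z\subset|\U|$ where $W$ has a solution is a non-empty union of types, disjoint from $\X_t$. It is closed by Lemma \ref{L:open}. Since $\gr$ preserves types, $\U\setminus Z$ is good provided that it is quasi-compact.

Let $q:S\ra\U$ be a chart, and form $\delta$ and $\T$ for $q^\ast W$. We claim that every $y_0\in q^{-1}(Z)$ has a neighbourhood all of whose points $y$ satisfy
\begin{equation}\label{E:double}
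\text{there is $y'\in|S|$ with $q(y')=q(y)$ and $\delta(y')\geq2\delta(y)$.}
\end{equation}

Take $\Spa(F,F^+)\ra S$ sending the closed point $s$ to $y_0$, and let $x$ be its image in $\U$. Apply Lemma \ref{L:deg} to the HN reduction of $x$ and to $V_\chi$. As $\gr\,x\in\U$, we get a map from $D=\underline{\Z_p}\times\Spa(F,F^+)$ to $\U$. Put $D'=D\times_\U S$. The morphisms $\gamma_z$ define a map $D'\ra\T$, $(z,y')\mapsto(y_0,y',\gamma_z)$. Let $\tau$ be the image of a point of $D'$ above $(0,s)$. There $\gamma$ is the projection of $W_{\gr\,x}$ onto its highest weight line $\mathbf{1}$, followed by the inclusion in $W_x$. All solutions of $W_{\gr\,x}$ lie on that line. So Lemma \ref{L:key} gives an open neighbourhood $\Omega$ of $\tau$ on which $\delta(y')\geq2\delta(y)$.

Since $D'\ra D$ is open, some point of $D'$ above a point $(z,s)$ with $z\neq0$ also maps into $\Omega$. For this $z$, consider
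\[\Phi:S\times_\U S\ra\T,\qquad(y,y',g)\mapsto(y,y',z^wg).\]
The open set $\Phi^{-1}(\Omega)$ contains a point with first coordinate $y_0$. The first projection $S\times_\U S\ra S$ is open, so the claim follows.

Thus \eqref{E:double} holds on an open set $O\supset q^{-1}(Z)$. Start from any $y\notin q^{-1}(Z)$, so that $\delta(y)>0$, and apply \eqref{E:double} as long as the point stays in $O$. As $\delta$ is bounded, the process stops. Hence $|\U|\setminus Z=q(|S|\setminus O)$, which is quasi-compact. \qed

\section{Separatedness}

A \emph{degeneration} of a geometric point $x$ of $\X_t$ is a point obtained from it by finitely many field extensions and steps $x\mapsto\gr_\sigma x$, all inside $\X_t$. Two points are \emph{S-equivalent} if they have a common degeneration. Here we disregard $F^+$.

\begin{theorem}\label{T:sep}
S-equivalence is an equivalence relation on $|\X_t|$, and the quotient $\M_t$ is compact Hausdorff. The diagonal of $\X_t^{st}$ is proper.
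\end{theorem}

Fix a faithful representation $V$ of $H$, of dimension $n$. Let $\ov{H}$ be the closure of the image of $H$ in $\prod_{k=1}^n\PP(\mathrm{End}\wedge^kV)$. It is a variety of complete collineations. For geometric points $x,x'$ of $\Hc$ over the same field, a \emph{limit isomorphism} is a tuple of non-zero morphisms $\gamma_k:\wedge^kx(V)\ra\wedge^kx'(V)$ whose generic fibre lies in the corresponding twist of $\ov{H}$.

\begin{lemma}\label{L:limits}
Suppose that there is a limit isomorphism between $x,x'\in\X_t$. Then there are $\lambda\in X_\ast(A)$, a reduction $\sigma$ of $x$ to $P(\lambda)$ and a reduction $\sigma'$ of $x'$ to $P(-\lambda)$ such that $\gr_\sigma x\simeq\gr_{\sigma'}x'$ lies in $\X_t$. If $x$ is $t$-stable, then $\gamma_1$ is an isomorphism.
\end{lemma}
\begin{proof}
By the Cartan decomposition of $H(\ov{K}((z)))$, every $\ov{K}$-point of $\ov{H}$ has the form $h'e_\lambda h^{-1}$, where $h,h'\in H(\ov{K})$, $\lambda\in X_\ast(T)$ is dominant and $e_\lambda=\lim_{z\to0}\lambda(z)$. Let $V=V_1\oplus\dots\oplus V_s$ be the decomposition by increasing $\lambda$-weights, and $k_j=\dim V_{\leq j}$. The component of $e_\lambda$ of index $k_j$ is the projection on $\det V_{\leq j}$. The component of index $k_{j-1}+1$ is the projection on $\det V_{<j}\otimes V_j$. So the point determines the flags $(hV_{\geq j})$ and $(h'V_{\leq j})$, and isomorphisms up to scalars between their graded pieces, induced by $h'h^{-1}$.

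Our point is $K$-rational, so the $H\times H$-orbit of $e_\lambda$ is stable under $\mathrm{Gal}(\ov{\Q}_p/\Q_p)$. Two $H$-conjugate flags fixed by the same Borel subgroup are equal. Hence all Galois conjugates of $\lambda$ define the same $V_j$. Replacing $\lambda$ by their sum, we may assume $\lambda\in X_\ast(A)$. The two flags then define reductions $\sigma$ and $\sigma'$. Let $M$ be the centralizer of $\lambda$, and $x_M,x_M'$ the induced modifications of $M$-bundles.

Each $\gamma_k$ is a morphism between $t$-semistable objects of slope $0$, so it identifies its coimage with its saturated image, and both have degree $0$. For $k=k_j$ this shows that $\det x_M(V_{\leq j})\simeq\det x'_M(V_{\leq j})$ has degree $0$. So all $x_M(V_j)$ are $t$-semistable of slope $0$, and $\gr_\sigma x\in\X_t$. For $k=k_{j-1}+1$ we then get isomorphisms
\[\phi_j:x_M(V_j)\simeq x_M'(V_j).\]
Let $\widetilde{M}=M\cdot\G_m^s\subset\prod_j\GL(V_j)$. The map $\phi=(\phi_j)$ respects the $\widetilde{M}$-structures generically, hence everywhere. It induces an automorphism of the trivial torsor under the torus $\widetilde{M}/M$, that is, an element $a\in(\widetilde{M}/M)(\Q_p)$. Let $Z_M$ be the centre of $M$. We have an exact sequence
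\[1\ra Z_M\ra Z_M\cdot\G_m^s\ra\widetilde{M}/M\ra1.\]
Since $H$ is adjoint and quasi-split, $Z_M$ is an induced torus and $H^1(\Q_p,Z_M)=0$. So $a$ lifts to a central element $\tilde{a}\in\widetilde{M}(\Q_p)$, and $\tilde{a}^{-1}\phi$ is an isomorphism $x_M\simeq x_M'$.

Finally, if $\lambda\neq0$, then $\det V_s$ is a non-trivial dominant character of $P(\lambda)$ which vanishes on $v_t(\sigma)$. So $x$ is not $t$-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sep}]
Let $x,x'$ be families in $\X_t$ over an affinoid perfectoid space. The equations of $\ov{H}$ amount to the vanishing of sections of vector bundles. So by (B1), limit isomorphisms modulo $(\Q_p^\times)^n$ form a diamond $\ov{R}$ which is proper over the base. There is a map $\mathrm{Isom}(x,x')\ra\ov{R}$, $g\mapsto(\wedge^kg)$.

Suppose that $x$ is $t$-stable. By Lemma \ref{L:limits} the continuous function $|\det\gamma_1|/\|\gamma_1\|^n$ is positive on $\ov{R}$, hence bounded above and below. Since $H\subset\SL(V)$, the sheaf $\mathrm{Isom}(x,x')$ is closed in $\Hom(x(V),x'(V))$, and $\det=1$ on it. Hence it lies in finitely many translates of the shell. It is therefore quasi-compact and partially proper, so proper.

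For the first assertion, choose a chart $S\ra\X_t$, using Theorem \ref{T:Langton}. Let $\mathbf{B}$ be the Berkovich spectrum of $S$, a compact Hausdorff quotient of $|S|$. Let $E\subset\mathbf{B}\times\mathbf{B}$ be the closure of the image of $S\times_{\X_t}S$. It is contained in the image of $\ov{R}$, which is compact. So pairs in $E$ are S-equivalent, by Lemma \ref{L:limits}.

Conversely, let $y,y'\in\mathbf{B}$ lie above two degenerations of one rank one point $x$. These degenerations are in the closure of $x$, and $S\ra\X_t$ is open. So all neighbourhoods of $y$ and $y'$ contain points above $x$, and $(y,y')\in E$.

In particular any two degenerations of a point have a common degeneration, which gives transitivity. It also follows that S-equivalence on $\mathbf{B}$ is the composite relation $E\circ E$, which is closed. The quotient of a compact Hausdorff space by a closed equivalence relation is compact Hausdorff, and this quotient is $\M_t$.
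\end{proof}

\section{Flips and the fully Hodge-Newton decomposable case}

Let $t$ be a wall, and let $t_-<t<t_+$ lie in the adjacent chambers. By continuity of degrees, $\X_{t_\pm}\subset\X_t$. These inclusions induce continuous maps $\pi_\pm:\M_{t_\pm}\ra\M_t$. Let $\mathbf{Z}_t\subset\M_t$ be the set of classes of points of $\X_t$ induced from a modification of $M_\alpha$-bundles with $d_0\neq0$, for some $\alpha$.

\begin{theorem}\label{T:flip}
\begin{enumerate}
\item $\mathbf{Z}_t$ is non-empty, closed and nowhere dense. The preimage of its complement in $\X_t$ is $\X_{t_-}\cap\X_{t_+}$.
\item The maps $\pi_\pm$ are surjective, and are homeomorphisms over $\M_t\setminus\mathbf{Z}_t$.
\item A point of $\X_{t_-}$ (resp.\ $\X_{t_+}$) lies over $\mathbf{Z}_t$ if and only if it has a reduction to some $P_\alpha$ with $d_t=0$ and $d_0<0<d_1$ (resp.\ $d_1<0<d_0$).
\end{enumerate}
In particular neither of $\X_{t_-}$, $\X_{t_+}$ contains the other.
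\end{theorem}
\begin{proof}
Put $\V=\X_{t_-}\cap\X_{t_+}$, and let $V$ be faithful. If $x\in\V$, a subspace of $x(V)_K$ with $\deg_t=0$ has $\deg_{t_\pm}\leq0$, hence $\deg_0=\deg_1=0$. So the degenerations of $x$ for $t$, $t_-$ and $t_+$ are the same, and they lie in $\V$. As $\V$ is open, it also contains every point having a degeneration in $\V$. Thus $\V$ is a union of S-equivalence classes for each of the three parameters, and these classes agree. Its image in $\M_t$ is open, and it is dense by Lemma \ref{L:dense} (1).

A point $x\in\X_t$ is outside $\X_{t_\pm}$ if and only if it has a reduction $\sigma$ with $d_{t_\pm}(\sigma)>0\geq d_t(\sigma)$. As there is no other wall between $t$ and $t_\pm$, this means that $d_t(\sigma)=0$ and $\pm d_0(\sigma)<0$. Then $v_t(\sigma)=0$, so $\gr_\sigma x\in\X_t$ and $x$ lies over $\mathbf{Z}_t$. Conversely, if $x\in\X_t$ is induced from $M_\alpha$ with $d_0\neq0$, then $x(V)$ has a summand with $\deg_t=0\neq\deg_0$, so $x\notin\V$. Such points exist by Lemma \ref{L:dense} (2). This proves (1) and (3).

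The maps $\pi_\pm$ are closed, being continuous maps of compact Hausdorff spaces. They have dense image and are bijective over $\M_t\setminus\mathbf{Z}_t$. This proves (2). The last assertion follows from the surjectivity of $\pi_\pm$ over $\mathbf{Z}_t$.
\end{proof}

We recover the main results of \cite{CFS} and \cite{Sh}, in their form for closed Schubert varieties.

\begin{corollary}\label{C:HN}
The following are equivalent:
\begin{enumerate}
\item $(G,\mu)$ is fully Hodge-Newton decomposable,
\item there is no wall,
\item $\Gr^{[b]}_{\leq\mu^{-1}}=\Gr^{ss}_{\leq\mu^{-1}}$,
\item $\Gr^a_{\leq\mu}=\Gr^{wa}_{\leq\mu}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Without walls, all $\X_t$ equal their intersection $\X^\circ$, which gives (3) and (4). If $t$ is the first wall, then $\X_{t_-}\not\subset\X_{t_+}$, so $\X_{t_-}\neq\X^\circ$ and (3) fails. Likewise (4) fails, by considering the last wall.

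The triples $(\alpha,a,\lambda)$ and $(-w_0\alpha,-a,w_0\lambda)$ give the same wall, so it suffices to consider $a<0$. Thus (2) says that $\lan\varpi_\alpha,\mu^\ast\ran+c_\alpha\leq1$ for all $\alpha$. This is the minuteness condition, which is equivalent to (1) by \cite{GHN}; see also \cite{CFS} 4.3.
\end{proof}

\begin{example}\label{Ex}
Take $H=\mathrm{PGL}_n$, and modifications $W_0\subset W_1$ of rank $n$ bundles of degrees $1$ and $2$. Then $G$ is anisotropic, and so is $J_b$ if $n$ is odd. Both flag varieties are $\PP^{n-1}$. A subspace of dimension $k$ and degrees $(0,1)$ has $d_0=-k/n$ and $d_1=1-2k/n$. The walls are the numbers $k/(n-k)$ for $1\leq k<n/2$.

For $n=3$ the only wall is $1/2$. The set $\mathbf{Z}_{1/2}$ is the class of $L\oplus Q$, where $L=(\Ol\subset\Ol(1))$ and $Q=(\Ol(1/2)=\Ol(1/2))$. The flip
\[[\PP^2/G(\Q_p)]\dashrightarrow[\PP^2/J_b(\Q_p)]\]
removes the non-split extensions $0\ra L\ra W\ra Q\ra0$, which form the non-basic Newton stratum. It inserts the non-split extensions $0\ra Q\ra W\ra L\ra0$, which form the non-admissible locus. Both spaces of extensions are $H^1(\Ol(-1/2))$.
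\end{example}

\section{Application to Shimura varieties}

\subsection{The statement}
Let $(\mathsf{G},\mathsf{X})$ be a Shimura datum of abelian type, of dimension $d$, with $\mathsf{G}$ adjoint and anisotropic over $\Q$. The prime $p$ is arbitrary. Write $\mathsf{G}_{\Q_p}=G\times G'$, where the Hodge cocharacter $\mu$ is trivial on $G'$ (one may take $G'=1$). Fix a compact open subgroup $\K'\subset G'(\Q_p)$ and a neat compact open subgroup $\K^p\subset\mathsf{G}(\mathbb{A}_f^p)$. For $\K\subset G(\Q_p)$ compact open, let $\Sh_\K$ be the Shimura variety over $C$ of level $\K\K'\K^p$. It is smooth and projective. Let $\Sh_\infty$ be the limit of the associated diamonds, and $\Sh_\infty^{ss}$ the preimage of $\Fl(G,\mu^{-1})^{ss}$ under the Hodge-Tate period map $\pi_{HT}$. This is the open Harder-Narasimhan stratum of \cite{Sh} section 8.

Let $\Bun_{G,\mu}\subset\Bun_G$ be the open substack corresponding to $B(G,\mu)$. It is the image of $\Fl(G,\mu^{-1})$. By \cite{DHKZ} Theorem I, with the equivariance included in the definition of \cite{Kim}, and after imposing the level $\K'$, there is a v-stack $\I\ra\Bun_{G,\mu}$ with a $G(\Q_p)$-equivariant isomorphism
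\begin{equation}\label{E:Igusa}
\Sh_\infty=\I\times_{\Bun_G}\Fl(G,\mu^{-1}),
\end{equation}
whose second projection is $\pi_{HT}$. The map $\I\ra\Bun_{G,\mu}$ is proper, since its base change $\pi_{HT}$ along a v-cover is proper. Define
\[\mathcal{Z}=\I\times_{\Bun_G,h_1}\Hc,\]
and let $\Y_t^{st}\subset\Y_t\subset\mathcal{Z}$ be the preimages of $\X_t^{st}\subset\X_t$.

\begin{theorem}\label{T:global}
\begin{enumerate}
\item For every $t$, the stack $\Y_t$ is quasi-compact, and $\Y_t^{st}$ is a rigid orbifold of dimension $d$. If $(G,\mu)$ is coprime and $t$ is not a wall, $\Y_t$ is a proper rigid orbifold.
\item In the first chamber $\Y_t=[\Sh^{ss}_\infty/G(\Q_p)]$. If $G$ is anisotropic, this is $\Sh_{G(\Q_p)}$.
\item In the last chamber $\Y_t=\coprod_j[\Fl(G,\mu)^{wa}/\Gamma_j]$, for finitely many discrete cocompact subgroups $\Gamma_j\subset J_b(\Q_p)$.
\end{enumerate}
\end{theorem}

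\subsection{Slices}
We identify smooth rigid spaces with their diamonds. This is fully faithful (\cite{SW} 10.2.3) and preserves \'etale sites (\cite{S} 15.6). The next lemma is an analytic form of the slicing argument of Deligne-Mumford \cite{DM}.

\begin{lemma}\label{L:slice}
Let $\Y$ be a small v-stack with proper diagonal. Let $P\ra\Y$ be a v-cover by a smooth partially proper rigid space of dimension $d'$. Assume that $R=P\times_\Y P$ is a rigid space, and that $p_1:R\ra P$ is smooth of relative dimension $e$. Assume also that the automorphism sheaf of each geometric point of $\Y$ embeds in some $\GL_n$. Then $\Y$ is a rigid orbifold of dimension $d'-e$.
\end{lemma}
\begin{proof}
The map $R\ra P\times P$ is proper, so $R$ is partially proper. The automorphism group of a point over $\Spa(F,\Ol_F)$ is a proper rigid group which injects into $\GL_n$, so it is finite. Hence $R\ra P\times P$ is finite.

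Let $y:\Spa(F,F^+)\ra P$ be a geometric point. As $P$ has no boundary (cf.\ \cite{Te}), there are an affinoid open $U'\subset P$, a closed embedding of $U'$ in a unit polydisc with coordinates $T_j$, and $\rho\in C$ with $0<|\rho|<1$, such that the rank one point of $y$ lies in $U=\{|T_j|\leq|\rho|\text{ for all }j\}$. All specializations in $P$ of points of $U$ lie in $U'$.

Let $L$ be the fibre of $p_1:p_2^{-1}(U)\ra P$ over $\Spa(F,\Ol_F)$. It is non-empty, smooth of dimension $e$, and \emph{finite} over $U_F$. Noether normalization (\cite{BGR} 6.1.2) uses only substitutions $X_i\mapsto X_i+X_j^k$. So there is an $e$-tuple $f$ of polynomials in the $T_j/\rho$, with \emph{integer} coefficients, such that $f\circ p_2$ is a finite surjection from $L$ to the unit polydisc of dimension $e$ over $F$. In characteristic zero this map is \'etale over a dense Zariski open subset, and $\Z^e$ is Zariski dense in the polydisc. So it is \'etale at some $r\in L(F)$ with $c=f(p_2(r))\in\Z^e$.

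Both $f$ and $c$ are defined over $C$. Let $W\subset U'$ be the locus of points $u$ such that $f(u)=c$ and such that $f\circ p_2$ is \'etale on $p_1^{-1}(u)$ at the identity arrow. It is Zariski locally closed, and smooth of dimension $d'-e$. Composition with an arrow identifies fibres of $p_1$ compatibly with $p_2$. Hence $p_2(r)\in W$, and $(p_1,f\circ p_2)$ is \'etale at every point of $p_2^{-1}(W)$. So $p_1:p_2^{-1}(W)\ra P$ is \'etale. This is the base change of the separated map $W\ra\Y$ along a v-cover, so $W\ra\Y$ is \'etale (\cite{S} 10.11).

By partial properness, $r$ extends to an $(F,F^+)$-point of $R$ above $y$. Its image under $p_2$ lies in $U'$, hence in $W$. So the image of $W\ra\Y$ contains the image of $y$. Letting $y$ vary, we get an \'etale cover $\widetilde{W}\ra\Y$ by a smooth rigid space. Then $\widetilde{W}\times_\Y\widetilde{W}$ is \'etale over $\widetilde{W}$ and finite over $\widetilde{W}\times\widetilde{W}$.
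\end{proof}

\subsection{Proof of Theorem \ref{T:global}}
Part (2) follows from \eqref{E:Igusa} and Theorem \ref{T:chambers}. If $G$ is anisotropic, then $G(\Q_p)$ is compact and every point of $\Fl(G,\mu^{-1})$ is semistable.

\emph{Quasi-compactness.} We first check that $h_1(\X_t)\subset\Bun_{G,\mu}$. Let $x\in\X_t$, and let $\nu$ be the HN vector of the bundle $\E_1$. If $\lan\alpha,\nu\ran>0$, the canonical reduction of $\E_1$ induces a reduction to $P_\alpha$ with $d_1=\lan\varpi_\alpha,\nu\ran>0$. Then $d_0<0$, so $\lan\varpi_\alpha,\nu\ran\leq\lan\varpi_\alpha,\mu^\ast\ran$ by \eqref{E:degrees}. Since $\mu^\ast$ is dominant, these inequalities at the breaks of $\nu$ imply that $\nu$ is bounded by the Galois average of $\mu^\ast$. The Chern class of $\E_1$ is that of $\E_b$, so $\E_1\in\Bun_{G,\mu}$.

It follows that $\Y_t\ra\X_t$ is proper. By Theorems \ref{T:Langton} and \ref{T:sep}, $\Y_t$ is quasi-compact and $\Y_t^{st}$ has proper diagonal.

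\emph{A rigid analytic presentation.} Fix $\K$ and write $\Sh=\Sh_\K$. By \eqref{E:Igusa}, the map $\Sh\ra\I$ is a v-cover. It factors through a separated \'etale map $\Sh\ra\mathcal{Z}$, because $[\Sh_\infty/G(\Q_p)]$ is the open locus in $\mathcal{Z}$ where $\E_0$ is semistable.

As $\mu$ is minuscule, $\Sh\times_\I\mathcal{Z}=\Sh\times_{\Bun_G}\Hc$ is the bundle of flags of type $\mu$ in the fibre of $\E_1$ at $\infty$ (\cite{SW} 19.4.2). By the construction of $\pi_{HT}$, the completion of $\E_1$ along $\infty$ is the lattice of horizontal sections of the de Rham torsor over $\Ol\mathbb{B}_{dR}^+$. So its fibre at $\infty$ is the pullback of the de Rham torsor on $\Sh$ (\cite{S13} Theorem 7.2, \cite{CS} section 2, \cite{PR} 2.6). Hence $\Sh\times_\I\mathcal{Z}$ is a smooth proper rigid space of dimension $2d$.

The sheaf $\Sh\times_\I\Sh$ is \'etale over $\Sh\times_\I\mathcal{Z}$. It is therefore a rigid space, smooth of relative dimension $d$ over $\Sh$. Now let $\Y\ra\I$ be any map for which $P=\Sh\times_\I\Y$ is a smooth rigid space. Then
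\begin{equation}\label{E:groupoid}
P\times_\Y P=P\times_{\Sh}(\Sh\times_\I\Sh)
\end{equation}
is a rigid space, smooth of relative dimension $d$ over $P$.

\emph{Proof of (1).} Take $\Y=\Y_t^{st}$. Then $P$ is a partially proper open subspace of the flag bundle. The automorphisms of a geometric point of $\Y$ embed in those of its image $x\in\X_t^{st}$. These act faithfully on the fibre of $x(V)_0$ at $\infty$, for $V$ faithful, because an endomorphism of $x(V)$ has saturated image. So Lemma \ref{L:slice} applies with $d'=2d$ and $e=d$. The last assertion of (1) follows from Theorem \ref{T:chambers} (3).

\emph{Proof of (3).} Let $\mathrm{Ig}$ be the fibre of $\I$ at $\E_b$. It is proper over $C$, and the basic locus of $\I$ is $[\mathrm{Ig}/J_b(\Q_p)]$. Choose a torsion-free compact open subgroup $\mathsf{L}\subset J_b(\Q_p)$, and take $\Y=[\mathrm{Ig}/\mathsf{L}]$. This stack is proper, and it is \'etale over $\I$. So $P$ is \'etale over $\Sh$ and partially proper. The automorphism groups embed in $\mathsf{L}$. By \eqref{E:groupoid} and Lemma \ref{L:slice} with $d'=e=d$, the stack $\Y$ is a quasi-compact rigid orbifold of dimension $0$. Its stabilizers are finite subgroups of $\mathsf{L}$, hence trivial, so $\Y$ is a finite set.

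Thus $\mathrm{Ig}$ is a profinite set consisting of finitely many free $\mathsf{L}$-orbits. Its $J_b(\Q_p)$-orbits are finite in number, open and compact, and their stabilizers $\Gamma_j$ are discrete and cocompact. By Theorem \ref{T:chambers}, in the last chamber
\[\Y_t=[(\mathrm{Ig}\times\Fl(G,\mu)^{wa})/J_b(\Q_p)]=\coprod_j[\Fl(G,\mu)^{wa}/\Gamma_j].\]
This completes the proof. \qed

\begin{thebibliography}{DHKZ}
\bibitem[BH]{BH} H. Boden, Y. Hu, \emph{Variations of moduli of parabolic bundles}, Math. Ann. 301 (1995).
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Grundlehren 261, Springer, 1984.
\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[CFS]{CFS} M. Chen, L. Fargues, X. Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021).
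\bibitem[CI]{CI} C. Cornut, M. Peche Irissarry, \emph{Harder-Narasimhan filtrations for Breuil-Kisin-Fargues modules}, Ann. H. Lebesgue 2 (2019).
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[DOR]{DOR} J.-F. Dat, S. Orlik, M. Rapoport, \emph{Period domains over finite and $p$-adic fields}, Cambridge Tracts in Math. 183, 2010.
\bibitem[DM]{DM} P. Deligne, D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Dr]{Dr} V. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. 10 (1976).
\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).
\bibitem[Fal]{Fal} G. Faltings, \emph{A relation between two moduli spaces studied by V. G. Drinfeld}, Contemp. Math. 300 (2002).
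\bibitem[F1]{F1} L. Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. 156 (2020).
\bibitem[F2]{F2} L. Fargues, \emph{Th\'eorie de la r\'eduction pour les groupes $p$-divisibles}, preprint.
\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GHN]{GHN} U. G\"ortz, X. He, S. Nie, \emph{Fully Hodge-Newton decomposable Shimura varieties}, Peking Math. J. 2 (2019).
\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[Kim]{Kim} D. Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[La]{La} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
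\bibitem[MS]{MS} V. Mehta, C. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem[Mi]{Mi} Y. Mieda, \emph{On Siegel domains in $p$-adic period spaces}, arXiv:2611.40359.
\bibitem[NV]{NV} K. H. Nguyen, E. Viehmann, \emph{A Harder-Narasimhan stratification of the $B_{dR}^+$-Grassmannian}, Compos. Math. 159 (2023).
\bibitem[PR]{PR} G. Pappas, M. Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024).
\bibitem[PV]{PV} M. van der Put, H. Voskuil, \emph{Symmetric spaces associated to split algebraic groups over a local field}, J. Reine Angew. Math. 433 (1992).
\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).
\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
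\bibitem[Sa]{Sa} N. Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.
\bibitem[S1]{S13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[S2]{S} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[Sh]{Sh} X. Shen, \emph{Harder-Narasimhan strata and $p$-adic period domains}, arXiv:1909.02230.
\bibitem[ShW]{ShW} X. Shen, P. Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.
\bibitem[Shr]{Shr} V. Shram, \emph{Cocompactness in $p$-adic period domains}, arXiv:2611.40733.
\bibitem[Te]{Te} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).
\bibitem[Th]{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
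\bibitem[Va]{Va} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES 87 (1998).
\bibitem[Zh]{Zh} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
\end{thebibliography}

\end{document}
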